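\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Dn}{{\mathcal D}}
\newcommand{\Rn}{{\mathcal R}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\ve}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Asymptotically sharp lower bounds on maximal determinants of binary
matrices of every order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Write $\Dn(n)$ for the largest determinant of a $\{\pm1\}$-matrix of
order~$n$, and put $\Rn(n)=\Dn(n)/n^{n/2}$. We determine $\Dn(n)$
asymptotically. For an absolute constant $\delta>0$ and every~$n$,
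\[
\Rn(n)=O(n^{-\delta})+
\begin{cases}
1&\text{if } n\equiv0\bmod 4,\\
(2/e)^{1/2}&\text{if } n\equiv1\bmod 4,\\
2/e&\text{if } n\equiv2\bmod 4,\\
2\cdot11^3\,7^{-7/2}e^{-3/2}&\text{if } n\equiv3\bmod 4.
\end{cases}
\]
Thus the upper bounds of Hadamard, Barba, Ehlich--Wojtas and Ehlich are all
attained up to a factor $1-O(n^{-\delta})$, with no exceptional orders.
The proof does not assume the Hadamard conjecture. In particular,
$\Rn(n)>0.65$ for all large~$n$, so the conjecture of Rokicki \emph{et al.}\
that $\Rn(n)\ge1/2$ has at most finitely many exceptions.
\end{abstract}

\section{Introduction}\label{sec:intro}

Write $\Dn(n)$ for the largest determinant of an $n\times n$ matrix whose
entries are $\pm1$, and put $\Rn(n)=\Dn(n)/n^{n/2}$.
Hadamard~\cite{Hadamard} showed that $\Rn(n)\le1$ and posed the problem of
finding $\Dn(n)$. For $n>2$ equality requires $4\mid n$, and the
\emph{Hadamard conjecture} says that this condition is sufficient. In the
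other residue classes, Barba~\cite{Barba}, Ehlich~\cite{Ehlich1,Ehlich2} and
Wojtas~\cite{Wojtas} proved that
\begin{equation}\label{eq:upper}
\Dn(n)^2\le
\begin{cases}
(2n-1)(n-1)^{n-1}&\text{if } n\equiv1\bmod4,\\
(2n-2)^2(n-2)^{n-2}&\text{if } n\equiv2\bmod4,\\
4\cdot11^6\,7^{-7}n^7(n-3)^{n-7}&\text{if } n\equiv3\bmod4,\ n\ge63.
\end{cases}
\end{equation}
Hence $\Rn(n)\le c_\rho+O(1/n)$ for $n\equiv\rho\bmod4$, where
\begin{equation}\label{eq:constants}
c_0=1,\qquad c_1=\Big(\frac2e\Big)^{1/2},\qquad c_2=\frac2e,\qquad
c_3=\frac{2\cdot11^3}{7^{7/2}e^{3/2}}\approx0.6545.
\end{equation}

The general lower bounds in the literature are much weaker. Brent, Osborn and
Smith~\cite{BOS} border a Hadamard matrix of order $n-d$ at random, and obtain
$\Rn(n)\ge(1-o(1))(2/\pi e)^{d/2}$ when $d=o(n^{1/4})$. Under the Hadamard
conjecture they get $\Rn(n)>0.1133$. Unconditionally one can take
$d=O(n^{1/6})$ by Livinskyi~\cite{Livinskyi}, and $d=n^{o(1)}$ by more recent
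work (see Lemma~\ref{lem:orders}), but the resulting bounds tend to zero.
Alexeev, Jasper and Mixon~\cite{AJM} construct $\{\pm1\}$-matrices of all
orders with condition number tending to~$1$, and Young~\cite{Young} constructs
$n-O(n^{3/4})$ orthogonal rows whenever $4\mid n$. Neither result controls the
determinant to within a constant factor. The first two bounds
in~\eqref{eq:upper} are attained on sparse sequences of
orders~\cite{Brouwer,survey}. For the third, the best infinite family
in~\cite{survey} reaches about $0.48$ of the bound, and Egan, Kotsireas,
London and \'O~Cath\'ain~\cite[Problem~7]{EKLO} ask whether the ratio tends
to~$1$ along any sequence.

Our main result, Theorem~\ref{thm:main}, is that
\begin{equation}\label{eq:main}
\Rn(n)=c_\rho+O(n^{-\delta})\quad\text{for all } n\equiv\rho\bmod4,
\end{equation}
where $\delta>0$ is an absolute constant.

Informally, the method is as follows. If a matrix attains one of the
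bounds~\eqref{eq:upper}, then after division by $n^{1/2}$ it has at most seven
singular values that are not close to~$1$. Small matrices with the right
exceptional values can be written down, and we call them seeds. A Kronecker
product with a Hadamard matrix of order $N$ enlarges a seed, but it repeats
each exceptional value $N$ times. We enlarge the seed so that each occurs only
once. To do this we attach to each column of the seed one parallel class of a
net on about $N$ points. A net has a square number of points, and the squares
are too far apart to be bridged by bordering. The main work is therefore to
place a net inside a nearly Hadamard matrix whose order need not be close to a
square.

\S\ref{sec:flat} sets up some operations on orthogonal matrices that are close
to scaled $\{\pm1\}$-matrices, and \S\ref{sec:nets} uses them to embed nets
(Lemma~\ref{lem:strong}). \S\ref{sec:construction} describes the enlargement
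of a seed. In \S\ref{sec:bounds} we exhibit the seeds and
prove~\eqref{eq:main}. The construction is applied twice, the first time to
make a seed suited to the residue of $n$ modulo a large power of two.
\S\ref{sec:numerics} compares the result with earlier bounds.

Rokicki \emph{et al.}~\cite{Rokicki} conjectured, on the evidence of the
orders $n\le120$, that $\Rn(n)\ge1/2$ for all~$n$ (see~\cite[\S1]{BOS}).
Since $c_3>1/2$, our theorem proves this for all sufficiently large~$n$.

\section{Nearly flat orthogonal matrices}\label{sec:flat}

Implied constants are absolute, and $\|\cdot\|$ is the Euclidean norm of a
vector or the Frobenius norm of a matrix. A \emph{sign} vector or matrix has
entries $\pm1$. A \emph{flat} vector is a unit vector proportional to a sign
vector. We write $P_W$ for the orthogonal projection onto~$W$, $\langle\cdot
\rangle$ for linear span, $[N]=\{1,\dots,N\}$, and $\one$ and $J$ for the
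all-ones vector and matrix. For $m\le N$ we regard $\R^m$ as a subspace
of~$\R^N$. The symbol $H_m$ denotes a Hadamard matrix of order~$m$ whose first
row and column are all ones.

\subsection{Hadamard orders}

The following lemma is known. It comes from Craigen's method~\cite{Craigen}
together with sparse sums of Golay numbers; see Young~\cite[\S3]{Young}, who
draws on Mark~\cite{Mark} and Kolpakov~\cite{Kolpakov}. We include a short
proof of the form that we need.

\begin{lemma}\label{lem:orders}
There is a power of two $\gamma=n^{o(1)}$, with $\gamma\ge16$, such that every
positive multiple of $\gamma/4$ up to $n$ is a Hadamard order.
\end{lemma}
\begin{proof}
Golay pairs exist in all lengths $2^i10^j$~\cite{Turyn}. Since $\log_210$ is
irrational, the ratio of consecutive such lengths tends to~$1$. The greedy
algorithm therefore writes each $v\le n$ as a sum of $o(\log n)$ of them. This
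gives $s=o(\log n)$ sign sequences, of total length $2v$, whose aperiodic
autocorrelations sum to zero at each nonzero shift. Add an empty sequence to
make $s$ odd. Let $Z$ be the cyclic shift of order~$4v$. Placing the sequences
end to end as coefficients of $Z^0,\dots,Z^{2v-1}$ gives circulants $A_i$ with
$\sum A_iA_i^T=2vI$. The supports of the matrices $A_i$ and $Z^{-1}A_i^T$
partition the set of positions.

The matrices
$a_i=\left[\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right]^{\otimes(i-1)}
\otimes\left[\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right]
\otimes I_2^{\otimes(s-i)}$
satisfy $a_ia_j+a_ja_i=0$ and $a_ia_j^T+a_j^Ta_i=\delta_{ij}I$. So
$D=\sum_i(A_i\otimes a_i+Z^{-1}A_i^T\otimes a_i^T)$ satisfies
$D^2=2vZ^{-1}\otimes I$ and $D^T=(Z\otimes I)D$, whence $D^TD=2vI$.
Let $H$ be the Sylvester matrix indexed by $\F_2^s$, and let $\Delta$ be
diagonal with entries $(-1)^{Q(x)}$, where $Q(x)=\sum_{i<j}x_ix_j$.
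Each entry of $H\Delta a_iH$ or $H\Delta a_i^TH$ is a sum of
$(-1)^{Q(x)+l(x)}$, with $l$ affine, over a hyperplane on which $x_i$ is
constant. As $s-1$ is even, the quadratic part is nondegenerate there, and the
sum is $\pm2^{(s-1)/2}$. Thus $(I\otimes H\Delta)D(I\otimes H)$ is a multiple
of a Hadamard matrix of order $2^{s+2}v$. Doubling makes the power of two
independent of~$v$.
\end{proof}

We fix $n$ and this $\gamma$. Every matrix used below has order at most~$n$,
and this restriction is understood in all the lemmas.

\subsection{Patterns and splitting}

An \emph{$(N,t)$-pattern} is a square matrix with $N$ \emph{main} rows and $t$
\emph{spare} rows. The entries of the main rows are $\pm N^{-1/2}$. If $t>0$,
each column has exactly one nonzero entry in the spare rows, equal to
$\pm(t/N)^{1/2}$. Spare rows are used only to adjust the order in
\S\ref{sec:construction}.

A matrix $X$ has \emph{type $(N,t)$ with error $\ve$} if it is orthogonal and
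$\|X-S\|\le\ve$ for some $(N,t)$-pattern~$S$. Let $W_1,\dots,W_s$ be mutually
orthogonal subspaces of $\R^N$. We say that $X$ \emph{splits along} these
spaces, with error~$\ve$, if in addition
\[\|P_{W_i}X-S_i\|\le\ve\qquad(1\le i\le s),\]
where $S_1,\dots,S_s$ are the restrictions of $S$ to pairwise disjoint sets of
positions in the main rows. The point of the definition is that, for any
diagonal matrices $\Delta_i$ with diagonal entries~$\pm1$,
\begin{equation}\label{eq:switch}
X+\sum_i(\Delta_i-I)P_{W_i}X\ \text{ is within $(2s+1)\ve$ of the pattern }\
S+\sum_i(\Delta_i-I)S_i.
\end{equation}

We use two operations. The first is Di\c{t}\u{a}'s generalised Kronecker
product~\cite{Dita}. Let $h_1,\dots,h_g$ be an orthonormal basis of $\R^g$
consisting of flat vectors, and let $X_1,\dots,X_g$ have type $(N,t)$. To
\emph{juxtapose} the blocks $h_y\otimes X_y$, we tensor the main rows of $X_y$
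with~$h_y$ and put the results side by side. The spare rows of each $X_y$ are
kept, and are extended by zeros. The result is orthogonal of type $(gN,gt)$,
and the squares of the errors add.

The second operation is an approximate form of the bordering in Miyamoto's
construction~\cite{Miyamoto}.

\begin{lemma}\label{lem:double}
Let $0\le f,t\le m$. Suppose that $X$ has type $(m,0)$ and splits along
$W_1,\dots,W_s$, and that $Y$ has type $(m+f,t)$, both with error~$\ve$. Then
some matrix $\widetilde X$ of type $(4m+2f,2t)$ splits along the spaces
$\R^2\otimes\one_2\otimes W_i$ with error $O(\ve+(f+t)m^{-1/2})$.
\end{lemma}
\begin{proof}
Divide the rows of $Y$ into blocks of sizes $m,f,t$ and its columns into
blocks of sizes $m,f+t$. With $u=(1,1)^T/\sqrt2$ and $v=(1,-1)^T/\sqrt2$, put
\[
\widetilde X=\begin{bmatrix}
uu^T\otimes X&vv^T\otimes Y_{11}&vu^T\otimes Y_{12}\\
vv^T\otimes Y_{11}&uu^T\otimes X&vv^T\otimes Y_{12}\\
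vv^T\otimes Y_{21}&uv^T\otimes Y_{21}&I_2\otimes Y_{22}\\
e_2v^T\otimes Y_{31}&e_1v^T\otimes Y_{31}&(e_1u^T+e_2v^T)\otimes Y_{32}
\end{bmatrix}.
\]
Changing to the basis $u,v$ in each block column and in the first three block
rows gives $X\oplus X\oplus Y\oplus Y$, up to permutations. So $\widetilde X$
is orthogonal.

Replace $X$ and $Y$ by their patterns, at a cost of $O(\ve)$. Outside the two
blocks involving $Y_{22}$ and $Y_{32}$, the entries are now those of a
$(4m+2f,2t)$-pattern multiplied by factors $1+O(f/m)$. Removing these factors
costs $O(fm^{-1/2})$. The two exceptional blocks have norm $O((f+t)m^{-1/2})$,
as do the corresponding blocks of any pattern. Finally, the projection of
$\widetilde X$ onto $\R^2\otimes\one_2\otimes W_i$ consists of two diagonal
blocks $uu^T\otimes P_{W_i}X$.
\end{proof}

\begin{lemma}\label{lem:lines}
Let $a/2$ and $b/2$ be Hadamard orders, let $m=ab/4$, and let $f,t,Y,\ve$ be
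as in Lemma~\ref{lem:double}. Let the columns of $\Lambda$ be the indicator
vectors of $a$ disjoint $b$-subsets of $[ab+2f]$. For each of the following
properties there is a matrix $X$ of type $(ab+2f,2t)$ that has it, with error
\[O\Big(\ve+\big((f+t)(a+f+t)/m\big)^{1/2}\Big).\]
\begin{itemize}
\item[\rm(i)] Some $a$ columns of $X$ form the matrix $(ab)^{-1/2}\Lambda H_a$,
with zeros in the spare rows.
\item[\rm(ii)] (For $a\ge b$.) $X$ splits along the span of the first $b$
columns of~$\Lambda$. If $\omega$ is their sum divided by~$b$, then
$X^T\omega$ has $ab$ entries equal to $(ab)^{-1/2}$, and the others are zero.
\end{itemize}
\end{lemma}
\begin{proof}
Put $a'=a/2$ and $b'=b/2$. We apply Lemma~\ref{lem:double} to a scaled
Hadamard matrix $X_0$ whose rows $(x,i)$ form $a'$ groups of size~$b'$,
indexed by $0\le x<a'$. Each group gives a set of $b$ rows in each of the
first two block rows of $\widetilde X_0$. After a permutation of rows, these
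are the given $a$ sets.

(i) Take $X_0=m^{-1/2}H_{a'}\otimes H_{b'}$. It has $a'$ columns that are
constant on every group. Each gives four columns
$(\xi_1\pm\zeta_1)/\sqrt2$, $(\xi_2\pm\zeta_2)/\sqrt2$ of $\widetilde X_0$,
where $\xi_j$ comes from the $j$th copy of~$X_0$ and $\zeta_j$ comes from~$Y$.
Replace them by $(\xi_1\pm\xi_2)/\sqrt2$ and $(\zeta_1\pm\zeta_2)/\sqrt2$.
This is an orthogonal column operation. When applied with the patterns of $X_0$
and~$Y$, it gives entries of the correct size in the first $4m$ rows, as
before. The other rows add $O((f+t)/m)$ per altered column to the squared
error. The $a$ columns $(\xi_1\pm\xi_2)/\sqrt2$ form an orthonormal basis for
the column space of~$\Lambda$, so we may replace them by
$(ab)^{-1/2}\Lambda H_a$.

(ii) Index the columns of $H_{b'}$ modulo~$b'$, with column $0$ constant, and
take
\[X_0\big((x,i),(y,j)\big)=m^{-1/2}H_{b'}(i,y-x)\,H_{a'}(x,j).\]
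Summing first over $j$ shows that the rows are orthonormal. (Such matrices with
rank-one blocks go back to Kharaghani~\cite{Kharaghani}.) On group~$x$, column
$(y,j)$ is constant if $y\equiv x\bmod b'$ and has sum zero otherwise. Hence
$X_0$ splits exactly along the span of the indicators of the groups $x<b'$.
Each column is constant on exactly one of these groups. Negate columns to make
that constant positive. Then $\widetilde X_0$ has the required properties.
\end{proof}

The next lemma supplies $Y$ in all later applications of
Lemmas~\ref{lem:double} and~\ref{lem:lines}.

\begin{lemma}\label{lem:spare}
If $m>0$ and $t\ge0$ are multiples of $\gamma/2$ with $2\gamma t\le m$, then
there is a matrix of type $(m,t)$ with error $O(\gamma tm^{-1/2})$.
\end{lemma}
\begin{proof}
For $t=0$ use Lemma~\ref{lem:orders}. Otherwise put $a=t$ and write
$m+t=ab+2f$, where $b$ is a multiple of $\gamma/2$ and $0\le2f<\gamma t/2$.
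Then $ab/4+f$ is a multiple of $\gamma/4$, so Lemma~\ref{lem:lines}(i) applies
with $Y$ a scaled Hadamard matrix. It gives a matrix of type $(m+t,0)$ with
error $O(\gamma tm^{-1/2})$. Replace its $t$ distinguished columns by
$b^{-1/2}\Lambda$, which preserves orthogonality, and transpose. These columns
become the spare rows. Rescaling the entries and supplying the $2f$ missing
nonzero entries in the spare rows costs $O(\gamma tm^{-1/2})$.
\end{proof}

For a power of two $K$, let $\cE_K\subseteq\R^{K^2}$ be the space of vectors
that are constant on each part of a partition of $[K^2]$ into $K$ equal parts.
Thus we may take $\cE_{2K}=\R^2\otimes\one_2\otimes\cE_K$.

\begin{lemma}\label{lem:extend}
Let $m,N,t$ be multiples of $\gamma$ with $m\le N\le3m/2$ and
$0\le4\gamma t\le m$. Suppose that a matrix of type $(K^2m,0)$ splits along
spaces $\cE_K\otimes W_i$ with error~$\ve$. Then some matrix of type
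$(4K^2N,4K^2t)$ splits along the spaces $\cE_{2K}\otimes W_i$ with error
$O(\ve+K(N-m+\gamma t)m^{-1/2})$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:double} with $K^2m$, $2K^2(N-m)$ and $2K^2t$ in place of
$m$, $f$ and~$t$. Label the third block row by
$[4K^2]\times([N]\setminus[m])$.
\end{proof}

We refer to this operation as \emph{extending from $m$ to $N$ points}, with
$t=0$ unless stated otherwise.

\section{Embedding a net}\label{sec:nets}

An \emph{$r$-net of order $b$} is a set $\Omega$ of $b^2$ points with $r$
partitions into $b$ \emph{lines} of size~$b$, such that lines from different
partitions meet in exactly one point. Let $\omega=\one_\Omega/b$ and
$V_0=\langle\omega\rangle$. For $1\le j\le r$, let $U_j$ be spanned by the
indicators of the lines of the $j$th partition, and write
$U_j=V_0\oplus V_j$ orthogonally. The spaces $V_0,\dots,V_r$ are mutually
orthogonal. The product of two $r$-nets~\cite{MacNeish}, whose lines are
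products of lines with the same index~$j$, is an $r$-net with
\begin{equation}\label{eq:product}
V_0=V_0'\otimes V_0'',\qquad V_j=(V_0'\otimes V_j'')\oplus(V_j'\otimes U_j'').
\end{equation}

If $w$ is a power of two, the additive characters of $\F_w^2$ are orthogonal
sign vectors. We identify the group of characters with $\F_w^2$, and write
$W_0,\dots,W_w$ for its one-dimensional subspaces. Each span
$\langle W_j\rangle$ consists of the functions constant on the lines of one
parallel class of an affine plane. The \emph{binary $r$-net} of order $w\ge r$
is the one with $U_j=\langle W_j\rangle$ for $1\le j\le r$.

\subsection{Choosing the order of the net}

Call an $r$-net of order $s$ \emph{good} if $s$ is a Hadamard order and,
whenever $\gamma\mid m$, the subspace
$(V_0+\dots+V_r)^\perp\otimes\R^m$ of $\R^{s^2}\otimes\R^m$ has an orthonormal
basis of flat vectors. Each $V_j$ then also has such a basis, obtained from the
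columns of~$H_s$.

\begin{lemma}\label{lem:good}
Binary nets are good. For each prime $p\ge r$ there is a good $r$-net of order
$wp$, where $w\le\gamma^3(p+1)$ is a power of two.
\end{lemma}
\begin{proof}
For a binary net, tensor the remaining characters with the columns of~$H_m$.

For the second claim, let $w$ be the least power of $\gamma$ exceeding
$\gamma^2(p+1)$. Then $wp$ is a Hadamard order. Take the product of the binary
$(p+1)$-net of order $w$ with the affine plane over $\F_p$, whose spaces we
denote by $U_j''$, and keep the first $r$ partitions. For each nontrivial
character $\chi$ in $W=W_1\cup\dots\cup W_{p+1}$, choose an affine
$\F_\gamma$-line $\lambda_\chi$ through~$\chi$, so that these lines are
disjoint and $\lambda_\chi\cap W=\{\chi\}$. This can be done greedily. At most
$\gamma(p+1)w$ points must be avoided, while more than $w^2/\gamma$ lines pass
through $\chi$, and they have no other common points.

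Decomposing by characters shows that $(V_0+\dots+V_r)^\perp$ is the orthogonal
sum of the following spaces:
\begin{itemize}
\item the spaces $V_j$ of the product net, for $r<j\le p+1$;
\item the spaces $\chi\otimes\R^{p^2}$, for nontrivial $\chi$ on none of the
chosen lines;
\item for each nontrivial $\chi\in W_j$ with $1\le j\le p+1$, the orthogonal
complement of $\chi\otimes U_j''$ in
$\langle\lambda_\chi\rangle\otimes\R^{p^2}$.
\end{itemize}
After tensoring with $\R^m$, the first two kinds have bases obtained from
$H_{wp}\otimes H_m$ and from $H_{p^2m}$. A space of the third kind, multiplied
by~$\chi$, consists of the functions that are constant on each of $\gamma p^2$
equal cells and sum to zero on each of $p$ groups of $\gamma p$ cells. Here we
tensor the nonconstant columns of $H_{\gamma p}$ with the columns of~$H_{pm}$.
\end{proof}

The prime factor allows us to choose a line length that almost divides a
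given~$N$, as Lemma~\ref{lem:lines} requires. We use two results on primes.
There is an absolute constant $0<\theta<1$ such that, for large~$P$:
\begin{itemize}
\item the interval $(P-y,P]$ contains $\gg y/\log P$ primes if
$P^{1-\theta}\le y\le P$ (Hoheisel; see~\cite[Ch.~10]{IK});
\item $\sum_{p\le P}e^{2\pi ix/p}\ll P^{1-\theta}$ uniformly for
$P^2\le x\le P^{23}$ (a special case of Jutila's estimate~\cite{Jutila}; see
also~\cite{Sander}).
\end{itemize}

\begin{lemma}\label{lem:length}
Let $N$ be a large multiple of $\gamma$ with $\gamma\le N^{1/100}$, and put
$\eta=N^{-\theta/200}$. There are multiples $a,b$ of $\gamma$ such that $b$ is
a power of two times a prime $p\asymp N^{1/40}$, and
\[b^2\le ab\le N\le(1+\eta)b^2,\qquad N-ab\le\eta\gamma b.\]
\end{lemma}
\begin{proof}
Choose a power of two $u$ with $P=N^{1/2}/u\in[N^{1/40},2N^{1/40})$. Put
$x=N/(\gamma u)$ and $\beta=P^{-\theta/3}$. There are $\gg\beta P/\log P$
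primes in $((1-\beta)P,P]$. For $1\le l\le P$, the sum of $e^{2\pi ilx/p}$ over
these primes is $O(P^{1-\theta})$. By the Erd\H{o}s--Tur\'an
inequality~\cite[Ch.~2]{KN}, the number of them for which $x/p$ has fractional
part at most $\beta$ is $\beta$ times their total number, up to
$O(P^{1-\theta}\log P)$. This is positive for large~$N$. Take such a prime, and
put $b=up$ and $a=\gamma\lfloor x/p\rfloor$. Then $a$ is the largest multiple
of $\gamma$ not exceeding $N/b$. The inequalities follow since $\gamma\mid b$,
$(1-\beta)^2N\le b^2\le N$ and $3\beta\le\eta$.
\end{proof}

\subsection{Splitting along the net}

We first embed a bounded number of copies of the net, and then reduce that
number to one.

\begin{lemma}\label{lem:weak}
Let $N,\eta,b$ be as in Lemma~\ref{lem:length}, and suppose that
$\gamma,r\le\eta^{-1/50}$. There are an $r$-net of order $b$ in $[N]$, a power
of two $K=O(1)$, and a matrix of type $(K^2N,0)$ that splits along
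$\cE_K\otimes V_0,\dots,\cE_K\otimes V_r$ with error $O(\gamma r\eta^{1/20})$.
\end{lemma}
\begin{proof}
We factor $b$ into orders of good nets. First remove the factor $wp\le b^{1/5}$
given by Lemma~\ref{lem:good}, which leaves a power of two. While the remaining
factor exceeds $\eta^{-1/2}$, remove the largest power of two not exceeding its
fifth root. This stops after $O(1)$ steps at a power of two $b_0$ between
$\eta^{-2/5}$ and $\eta^{-1/2}$. All the factors are at least~$r$, and
$\gamma\mid b_0$. Our net is the product of the corresponding good nets.

We restore the factors in reverse order. For each partial product $b'$, we
prove the assertion for the net of order $b'$ in $[m]$, for \emph{every}
multiple $m$ of $\gamma$ with $b'^2\le m\le(1+\eta)b'^2$. For $b'=b_0$ the only
such $m$ is $b_0^2$, and the scaled character table splits exactly. Extending
twice, without adding points, we may take $K=4$.

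Suppose that the assertion holds for a power of two~$b'$, and let
$s\le b'^{1/4}$ be the next factor. Given $m$ for $sb'$, let $m'$ be the
largest multiple of $\gamma$ with $s^2m'\le m$. Then
$b'^2\le m'\le(1+\eta)b'^2$, so the hypothesis gives a matrix $X$ of type
$(K^2m',0)$ for the net of order~$b'$.

We claim that, for each $j$, some matrix $X_j$ of the same type splits along
$\cE_K\otimes U_j$ with error $O(\gamma b'^{-1/4})$. Write $b'=g\ell$, where
$g\le\ell\le2g$ are powers of two. Let $m''$ be the largest multiple of
$\gamma$ with $gm''\le m'$, and $a'$ the largest multiple of $\gamma$ with
$a'\ell\le m''$. Then $a'\ge b'$. The scaled matrix $H_{a'}\otimes H_\ell$
splits exactly along the span of the indicators of $b'$ disjoint $\ell$-sets.
Extend it from $a'\ell$ to $m''$ points, with error
$O(\gamma\ell/(b'\ell)^{1/2})=O(\gamma b'^{-1/4})$. Using the columns of
$H_g$, juxtapose the result with $g-1$ scaled Hadamard matrices of order
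$4m''$, giving it the constant column. This turns the $\ell$-sets into
$b'$-sets. Extend from $gm''$ to $m'$ points, with further error
$O(\gamma g/b')$, and then extend without adding points until $K$ is reached.
A permutation of $[m']$ carries the $b'$-sets to the lines of the $j$th
partition. This proves the claim.

Now use the good net of order~$s$. Put side by side the block
$s^{-1}\one_{s^2}\otimes X$, the blocks $h\otimes X_j$ with $h$ running through
a flat orthonormal basis of its space $V_j$ for each $1\le j\le r$, and a flat
orthonormal basis of the remaining space. This gives a matrix of type
$(K^2s^2m',0)$. By~\eqref{eq:product} it splits as required for the product
net. The blocks $h\otimes X_j$ add
$O((rs)^{1/2}\gamma b'^{-1/4})=O(\gamma rb'^{-1/8})$ to the error. Finally,
extend from $s^2m'$ to $m$ points, with further error $O(\gamma s/b')$. Since
$b'\ge\eta^{-2/5}$ and there are $O(1)$ steps, the lemma follows.
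\end{proof}

\begin{lemma}\label{lem:strong}
There is an absolute constant $c>0$ and, for each $r$, a power of two $k=O(r)$
with the following property. Let $N$ and $t$ be positive multiples of
$\gamma k^2$, with $N$ large and $t\le N^c$. Then there is an $r$-net in $[N]$,
containing at least $(1-N^{-c})N$ points, such that:
\begin{itemize}
\item[\rm(i)] some matrix $X$ of type $(N,t)$ splits along $V_0,\dots,V_r$ with
error $N^{-c}$;
\item[\rm(ii)] for $1\le j\le r$ and each multiple $t'$ of $\gamma$ in
$[0,2t]$, some matrix $X_j$ of type $(N,t')$ splits along $U_j$ with error
$N^{-c}$, and $X_j^T\omega$ is within $N^{-c}$ of $(N+t')^{-1/2}\one$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $K_0$ be twice the bound for $K$ in Lemma~\ref{lem:weak}, and let $k$ be
the least power of two with $k\ge(r+2)K_0^2$. Put $N_1=N/k^2$ and $t_1=t/k^2$.
Note that $\gamma,r,k\le t$. Apply Lemmas~\ref{lem:length} and~\ref{lem:weak}
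to~$N_1$. They give $a,b,\eta$ and a net $\Omega'\subseteq[N_1]$, whose spaces
we mark with primes. Call an error \emph{negligible} if it is
$O(t^{O(1)}\eta^{1/20})$. For small $c$ such errors are at most $N^{-c}$. One
more extension, this time with spare rows, gives $K\le K_0$ and a matrix $X'$
of type $(K^2N_1,K^2t_1)$ that splits along the spaces $\cE_K\otimes V_j'$ with
negligible error.

For $1\le j\le r$, apply Lemma~\ref{lem:lines}(i) to the lines of the $j$th
partition together with $a-b$ further $b$-sets. We obtain $Y_j$ of type
$(N_1,t_1)$ with negligible error. Its other columns are orthogonal to the $a$
distinguished ones, so $P_{U_j'}Y_j$ is the restriction of the distinguished
columns to~$\Omega'$. The first of them is within $O(\eta^{1/2})$ of~$\omega'$,
so $P_{V_0'}Y_j$ is within $O(\eta^{1/2})$ of the restriction of this one
column to~$\Omega'$. Hence $Y_j$ splits along $V_0'$ and $V_j'$ with negligible
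error. Put $Y_0=Y_1$.

Our net is the product of the binary net of order $k$ with $\Omega'$, inside
$\F_k^2\times[N_1]$. In the unused character group $W_0$, choose subgroups
$\Phi_0\subseteq\Phi$ of orders $K$ and $K^2$. Choose
$\psi_0,\dots,\psi_r\in W_0$ in distinct nontrivial cosets of~$\Phi$. The space
$\langle\Phi\rangle$ consists of the functions constant on $K^2$ equal cells.
We can therefore identify it isometrically with $\R^{K^2}$, by repeating and
scaling coordinates, so that $\langle\Phi_0\rangle$ corresponds to~$\cE_K$.
In this way we regard the main parts of the columns of $X'$ as vectors in
$\langle\Phi\rangle\otimes\R^{N_1}$. Juxtapose this block with the blocks
$k^{-1}\chi\otimes Y_{j(\chi)}$ for $\chi\notin\Phi$. Here $j(\chi)=j$ if
$\chi\in\psi_j\Phi_0$, or if $\chi\in W_j$ with $1\le j\le r$, and
$j(\chi)=0$ otherwise. We obtain a matrix of type $(N,t)$ with negligible
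error.

Apply to its main rows the orthogonal map that interchanges
\[\chi\otimes v\quad\text{and}\quad\psi_j\chi\otimes v
\qquad(\chi\in\Phi_0,\ v\in V_j',\ 0\le j\le r)\]
and fixes the orthogonal complement of these vectors. Call the result~$X$. In
each block, this multiplies certain of the parts along which the block splits
by the row signs~$\psi_j$. By~\eqref{eq:switch} the error is still negligible.
The projection of $X$ onto $\one\otimes V_j'$ is the part
$k^{-1}\one\otimes P_{V_j'}Y_j$ of block~$\psi_j$. For nontrivial
$\chi\in W_j$ with $1\le j\le r$, its projection onto $\chi\otimes U_j'$ is the
part $k^{-1}\chi\otimes P_{U_j'}Y_j$ of block~$\chi$. These parts lie in
distinct blocks, so~\eqref{eq:product} gives~(i).

For (ii), apply Lemma~\ref{lem:lines}(ii) with $ka$ and $kb$ in place of $a$
and~$b$. The errors are negligible because $N-k^2ab\le k^2\eta\gamma b$.
\end{proof}

\section{The enlargement construction}\label{sec:construction}

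Call a sign matrix \emph{even} if the product of the entries is the same for
all rows, and is the same for all columns. For a matrix whose order is
divisible by~$4$, this means that all inner products of rows, and of columns,
are divisible by~$4$. A \emph{seed} of \emph{size} $M$ and \emph{width}
$\kappa\ge0$ is a matrix
\begin{equation}\label{eq:seed}
\Sigma=M^{-1/2}\begin{bmatrix}\Theta&B\\C&0\end{bmatrix}
\end{equation}
of order $M+\kappa$, where $M\ge4$ is a Hadamard order, $\Theta$ is an even
sign matrix of order~$M$, and $B$, $C$ are sign matrices. Evenness is needed
for the following lemma.

\begin{lemma}\label{lem:sum}
The matrix $\Theta$ is a sum of an odd number $O(M^2)$ of Hadamard matrices.
\end{lemma}
\begin{proof}
A Hadamard matrix $H$ of order $M$ is even. By negating a row or a column or
both, we can give it the same row and column products as~$\Theta$. Then
$(\Theta-H)/2$ has even row and column sums, so modulo $2$ it is a sum of
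distinct matrices $(e_1-e_i)(e_1-e_j)^T$ with $i,j>1$. Thus $\Theta-H$ is a sum
of $O(M^2)$ matrices $\pm2(e_1-e_i)(e_1-e_j)^T$ and $\pm4e_ie_j^T$.

Each of these has the form $(I-\Pi)H'(I-\Pi')$, with $H'$ Hadamard and
$\Pi,\Pi'$ signed permutation matrices, and so is a sum of four Hadamard
matrices. For the first kind, take the transpositions $(1\,i)$ and $(1\,j)$,
and choose $H'$ with an odd number of entries $-1$ in the corresponding
$2\times2$ submatrix. For the second kind, let $\Pi$ and $\Pi'$ negate the
coordinates $i$ and~$j$.
\end{proof}

\subsection{Details of the construction}\label{subsec:details}

Fix a seed~\eqref{eq:seed} and a sufficiently large integer
$z\ge\max(M,\kappa,\gamma)$. Let $L$ be a large absolute constant. We enlarge
the seed to any order $\nu$ with
\begin{equation}\label{eq:nu}
z^L\le\nu\le n,\qquad\nu\equiv\kappa\bmod\gamma.
\end{equation}

\paragraph{Two systems of flat vectors.}
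Let $q$ be a power of two in $[z^4,2z^4)$, and put $\mu=Mq^2$. Adding pairs
$H,-H$ in Lemma~\ref{lem:sum}, write $\Theta=H^{(0)}+\dots+H^{(q)}$ with each
$H^{(d)}$ Hadamard. We use the affine plane on $\F_q^2$, in the manner of
McFarland~\cite{McFarland}. Let $L_d=qP_{\langle W_d\rangle}$ be the
$\{0,1\}$-matrix recording whether two points lie on a line of the $d$th
parallel class, and put
\[G=\mu^{-1/2}\sum_{d=0}^qH^{(d)}\otimes L_d.\]
Two distinct points lie on exactly one line, and $\sum H^{(d)}$ is a sign
matrix, so the columns of $G$ are flat. For $j\in[M]$, define
\[
h_{j,\chi}=\mu^{-1/2}H^{(d)}e_j\otimes\chi\quad(\one\ne\chi\in W_d),\qquad
h_{j,\one}=\mu^{-1/2}H_Me_j\otimes\one.
\]
These vectors form a flat orthonormal basis of $\R^\mu$, and
\begin{equation}\label{eq:G}
G(e_j\otimes\chi/q)=h_{j,\chi}\quad(\chi\ne\one),\qquad
G(e_j\otimes\one/q)=\mu^{-1/2}\Theta e_j\otimes\one.
\end{equation}
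Label the $q^2$ columns of $G(e_j\otimes I)$ as $g_{j,\chi}$, in any order.
By~\eqref{eq:G}, for fixed $j$ they form an orthonormal basis for the span of
$\Theta e_j\otimes\one$ and the vectors $h_{j,\chi}$ with $\chi\ne\one$.

Define linear maps $T_0,\dots,T_M$ on $\R^\mu$ as follows. The map $T_0$ sends
every $h_{i,\chi}$ to $g_{i,\chi}$. For $j\ge1$, choose a Hadamard matrix
$\Xi_j$ of order $M$ whose $j$th column is $\Theta e_j$, and put
\[
T_jh_{i,\chi}=\begin{cases}
g_{i,\chi}&\text{if } i=j,\\
h_{i,\chi}&\text{if } i\ne j,\ \chi\ne\one,\\
\mu^{-1/2}\Xi_je_i\otimes\one&\text{if } i\ne j,\ \chi=\one.
\end{cases}
\]
The maps $T_1,\dots,T_M$ are orthogonal, and all the vectors $T_jh_{i,\chi}$
with $0\le j\le M$ are flat.

\paragraph{An orthogonal matrix of order $\nu-\kappa$.}
Take $r=M$ in Lemma~\ref{lem:strong}, and put $Q=\gamma k^2$ and
$t=Q(\mu Qz)^3$. Write
\[\nu-\kappa=\mu(N+t)+f,\qquad Q\mid N,\quad0\le f<\mu Q.\]
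Then $\gamma\mid f$. Since $t\le z^{O(1)}$, the lemma applies if $L$ is large.
Let $X_{j,\one}$ be the matrix $X$ of part~(i). For $\chi\ne\one$, let
$X_{j,\chi}$ be the matrix $X_j$ of part~(ii) with $t'=t$, except that for one
pair $(2,\chi)$ we take $t'=t+f$. Juxtapose the blocks
$h_{j,\chi}\otimes X_{j,\chi}$. There are $\tau=\mu t+f$ spare rows, and we
multiply them on the left by $\tau^{-1/2}H_4\otimes H_{\tau/4}$. This gives an
orthogonal matrix $Z_0$ of order $\nu-\kappa$.

\paragraph{Inserting the seed.}
Let $T$ act as $T_j\otimes I$ on $\R^\mu\otimes V_j$ for $0\le j\le M$, and as
the identity on the orthogonal complement of these spaces in
$\R^{\nu-\kappa}$. Put $Z=TZ_0$. Define isometries
$E,F\colon\R^M\to\R^{\nu-\kappa}$ by
\[
Ee_j=e_j\otimes q^{-1}\one\otimes\omega,\qquad
Fe_j=Z_0^T\Big(q^{-1}\sum_\chi h_{j,\chi}\otimes\omega\Big).
\]
The enlarged matrix is
\[
\widehat\Sigma=\begin{bmatrix}Z&M^{-1/2}EB\\M^{-1/2}CF^T&0\end{bmatrix}.
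\]

\subsection{Properties of the construction}

\begin{lemma}\label{lem:singular}
The matrices $\widehat\Sigma$ and $\Sigma\oplus I$ have the same singular
values.
\end{lemma}
\begin{proof}
By~\eqref{eq:G}, $G$ acts as $M^{-1/2}\Theta$ on $\R^M\otimes\one$ and maps
$\R^M\otimes\one^\perp$ isometrically onto itself. The map $T_0$ is $G$
preceded by the orthogonal map that sends the $h_{j,\chi}$ to coordinate
vectors, and this map sends $q^{-1}\sum_\chi h_{j,\chi}$ to
$e_j\otimes\one/q$. Also $Z_0,T_1,\dots,T_M$ are orthogonal, and $V_0$ has
dimension one. Hence
\begin{equation}\label{eq:Z}
Z=M^{-1/2}E\Theta F^T+Z_1,
\end{equation}
where $Z_1$ vanishes on the range of $F$ and maps its orthogonal complement
isometrically onto the orthogonal complement of the range of~$E$. The lemma
follows.
\end{proof}

\begin{lemma}\label{lem:sign}
There is a sign matrix $A$ of order $\nu$ with
$\|\nu^{-1/2}A-\widehat\Sigma\|=O(z^{-3/2})$.
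\end{lemma}
\begin{proof}
For large $L$, errors of size $z^{O(1)}N^{-c/2}$ are $O(1/q)$, and we ignore
them. In particular we may interchange the scale factors $\nu^{-1/2}$ and
$(\mu N)^{-1/2}$.

Consider the main rows of $Z$. In block $(j,\one)$, the map $T$ replaces each
part $h_{j,\one}\otimes P_{V_i}X$ by $T_ih_{j,\one}\otimes P_{V_i}X$. If
$\chi\ne\one$, then $T_0$ and $T_j$ both send $h_{j,\chi}$ to $g_{j,\chi}$,
while the other $T_i$ fix it. So block $(j,\chi)$ becomes
\begin{equation}\label{eq:block}
g_{j,\chi}\otimes P_{U_j}X_{j,\chi}+h_{j,\chi}\otimes(I-P_{U_j})X_{j,\chi}.
\end{equation}
Replacing one flat vector by another is a change of row signs,
so~\eqref{eq:switch} applies in both cases. We take the main rows of $A$ from
the resulting patterns.

In the spare rows, replace each $X_{j,\chi}$ by its pattern. Each column
becomes a column of $H_4\otimes H_{\tau/4}$ multiplied by
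$\pm(t'/N\tau)^{1/2}=\pm(\mu N)^{-1/2}(1+O(f/t))$. We use these signs in~$A$.
The error is $O(\tau^{1/2}f/t)=O(z^{-3/2})$.

It remains to treat the border. Let the $j$th column of $E_0$ be the indicator
of the main rows with first index~$j$, with the spare rows included when $j=1$.
Let the $j$th column of $F_0$ be the indicator of the columns in the blocks
$(j,\chi)$. The net contains almost all of~$[N]$. The vector $Fe_j$ equals
$q^{-1}X_{j,\chi}^T\omega$ in each block $(j,\chi)$, and is zero elsewhere.
This is nearly constant for $\chi\ne\one$, by Lemma~\ref{lem:strong}(ii), and
has norm $1/q$ for $\chi=\one$. Hence
\begin{equation}\label{eq:EF}
\|Ee_j-(M/\nu)^{1/2}E_0e_j\|+\|Fe_j-(M/\nu)^{1/2}F_0e_j\|=O(1/q).
\end{equation}
Border $A$ with the sign matrices $E_0B$ and $CF_0^T$, and put any signs in the
corner. The additional error is $O((M\kappa)^{1/2}/q)=O(z^{-3})$.
\end{proof}

The next lemma will let us use $A$ to make a new seed.

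\begin{lemma}\label{lem:parity}
Let $A'$ be the leading submatrix of $A$ of order $\nu-\kappa$. All but at most
$\nu/z$ rows of $A'$ have the same product. There are $z$ disjoint quadruples
of rows of $A'$, each with entrywise product $1$ in all but at most $\nu/z$
places. The same statements hold for columns.
\end{lemma}
\begin{proof}
By~\eqref{eq:Z}, $ZZ^T=I+E(M^{-1}\Theta\Theta^T-I)E^T$, and $Z$ has operator
norm at most $M^{1/2}$. Lemma~\ref{lem:sign} and~\eqref{eq:EF} therefore give
\[\|A'A'^T-\nu I-E_0(\Theta\Theta^T-MI)E_0^T\|=O(\nu/z).\]
The entries of $\Theta\Theta^T-MI$ are divisible by~$4$. Two rows of $A'$ with
different products have inner product $2$ modulo~$4$. So there are
$O(\nu^2/z^2)$ such pairs, and the less common product occurs in $O(\nu/z^2)$
rows. For columns, use $Z^TZ$ and~$F_0$.

The rows of $H_4\otimes H_{\tau/4}$ fall into quadruples with product $\one$,
and so do the corresponding rows of~$A'$. For columns, choose four distinct
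nontrivial characters $\chi\in W_0$ with product~$\one$. The four blocks
$(1,\chi)$ use the same matrix $X_1$, for which we use the same pattern. The
part of this pattern corresponding to $U_1$ has squared norm
$O(\dim U_1)=O(N^{1/2})$, so at least half of its columns have $O(N^{1/2})$
nonzero entries. For each such column, \eqref{eq:block} shows that the four
corresponding columns of $A'$ have product $1$ outside $O(\mu N^{1/2}+\tau)$
rows.
\end{proof}

\section{An asymptotically sharp lower bound}\label{sec:bounds}

We attach a list of numbers to each residue $\rho$ modulo~$4$:
\[
\rho=0:\ \text{empty};\qquad
\rho=1:\ \sqrt2;\qquad
\rho=2:\ \sqrt2,\sqrt2;\qquad
\rho=3:\ \sqrt{4/7}\text{ and six copies of }\sqrt{11/7}.
\]
A square matrix is \emph{$(\rho,\ve)$-extremal} if it is within $\ve$ of a
matrix whose singular values other than $1$ are given by this list.

\begin{lemma}\label{lem:det}
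If $A$ is a sign matrix of order $n$ and $n^{-1/2}A$ is $(\rho,\ve)$-extremal
with $\ve\le1/4$, then $|\det A|/n^{n/2}=c_\rho+O(\ve)$.
\end{lemma}
\begin{proof}
Let $s_i$ be the singular values of $n^{-1/2}A$, and let $\sigma_i$ be the list
completed by ones, both in decreasing order. Mirsky's inequality~\cite{Mirsky}
gives $\sum(s_i-\sigma_i)^2\le\ve^2$. Put $\phi(s)=\log s-(s^2-1)/2$. Since
$\sum s_i^2=n$ and $\phi(1)=\phi'(1)=0$,
\[\log\big(|\det A|/n^{n/2}\big)=\sum\phi(s_i)=\sum\phi(\sigma_i)+O(\ve).\]
The last sum is $\log c_\rho$, because $\phi(\sqrt2)=\frac12\log(2/e)$ and
\[
6\phi(\sqrt{11/7})+\phi(\sqrt{4/7})
=3\log\tfrac{11}7+\tfrac12\log\tfrac47-\tfrac32.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:repair}
Suppose that, in a sign matrix of even order, all but $u$ rows have the same
product and all but $u'$ columns have the same product. Then the matrix can be
made even by changing at most $u+u'+1$ entries.
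\end{lemma}
\begin{proof}
Negate the first entry of each exceptional row. The product of all entries is
now~$1$, so the number of exceptional columns is even, and it is at most
$u'+1$. Negate the first entry of each of these columns.
\end{proof}

\begin{lemma}\label{lem:seeds}
For each $\rho$ and each large $z\ge\gamma$, there is a
$(\rho,O(1/z))$-extremal seed of size at most $z^{O(1)}$ and width
$\kappa\le\gamma+1$, with $\kappa\equiv\rho\bmod4$.
\end{lemma}
\begin{proof}
For $\rho=0$, take $\Theta=H_4$ and $\kappa=0$. For $\rho=2$, take
$\Theta=H_2\otimes J_2$ and $B=C^T=H_2\otimes(1,-1)^T$. Here
$\Theta\Theta^T=\Theta^T\Theta=4I_2\otimes J_2$ has eigenvalues $8,8,0,0$.

For $\rho=3$, let $Q_7$ be the matrix of the quadratic character of $\F_7$, so
that $Q_7^T=-Q_7$ and $Q_7Q_7^T=7I-J$. Take $M=28$ and
\[\Theta=I_7\otimes J_4+Q_7\otimes(J_4-2I_4).\]
Then $\Theta\Theta^T=\Theta^T\Theta=28I+4I_7\otimes J_4-4J_7\otimes I_4$. Its
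eigenvalues other than $28$ are $44$ (six times), $16$ (once) and $0$ (three
times). Let $B=C^T$ have columns $\one_7\otimes v$, with $v$ a nonconstant
column of~$H_4$. For $\rho=2$ and $\rho=3$ the matrix $\Theta$ is even, and the
columns of $B$ are an orthogonal basis of $\ker\Theta=\ker\Theta^T$. So these
seeds have exactly the required singular values.

For $\rho=1$ we start with a version of Brouwer's construction~\cite{Brouwer}.
Linnik's theorem~\cite[Ch.~18]{IK} states that each reduced residue class
modulo $u$ contains a prime of size at most $u^{O(1)}$. Choose a prime
$p\le z^{O(1)}$ such that $p+1$ is divisible by a power of two exceeding~$z^3$.
Let $H$ be the Kronecker product of the Sylvester matrix of order $8\gamma$ with
$H_{(p+1)/8\gamma}$, and let $\Gamma$ be Paley's conference matrix of order
$p+1$~\cite{Paley}. Index both by $\mathbb P=\F_p\cup\{\infty\}$, with $\infty$
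labelling the all-ones row and column of~$H$. For $w\in\F_p^2$, put
$l_x(w)=xw_1+w_2$ if $x\in\F_p$, and $l_\infty(w)=w_1$.

Form a sign matrix with rows
$(\sigma,x,i)\in\{\pm1\}\times\mathbb P\times\F_p$ and two kinds of column.
Column $w\in\F_p^2$ has entries $H(i,l_x(w))$. Column $(y,j)\in\mathbb P^2$ has
entries $\sigma\Gamma(x,y)H(i,j)$ for $x\ne y$, and $1$ for $x=y$. The two kinds
contribute the following amounts to the inner product of two rows:
\[
\begin{array}{lll}
x\ne x':&1&\text{and}\quad0,\\
x=x':&p(p+1)\delta_{ii'}-p&\text{and}\quad\sigma\sigma'p(p+1)\delta_{ii'}+p+1.
\end{array}
\]
Each row has sum $-p+(p+1)=1$. Adjoining a row of ones therefore gives a sign
matrix $A$ of order $v=2p^2+2p+1$ with $AA^T=(v-1)I+J$. All its rows have the
same product. Its column sums are $-(2p+1)$ for the first kind and $2p+1$ for
the second. Thus the column product is constant on each kind, and differs
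between the kinds.

We move $\kappa=\gamma+1$ rows and columns to the border. For
$3\le s\le2\gamma$, a binary vector space of size $8\gamma$ contains $s$
distinct nonzero vectors with sum zero. Indeed, choose $s-2$ of them with
nonzero sum~$\alpha$, and then an unused pair $\{\beta,\beta+\alpha\}$ not
containing zero. Hence there are $\mathcal I,\mathcal J\subseteq\F_p$, of sizes
$\kappa-3$ and~$\kappa$, such that the rows $\mathcal I$ of $H$ have
product~$\one$, and so do the columns~$\mathcal J$.

Move the columns $w=(0,j)$ of the first kind with $j\in\mathcal J$. Their
product is $1$ in all rows with $x\ne\infty$. Move the row of ones, the rows
$(1,0,i)$ with $i\in\mathcal I$, and one pair $(\pm1,0,i_0)$ with
$i_0\notin\mathcal I$. Since $|\mathcal I|$ is even, the product of these rows
is $1$ on the first kind of column, and is $-1$ on the second kind unless
$y=0$. By Lemma~\ref{lem:repair}, changing $O(p)$ entries makes the remaining
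submatrix even. Its order $M=v-\kappa$ is divisible by~$\gamma$. Setting the
corner to zero gives a seed within $O(p^{-1/2}+\gamma/p)=O(1/z)$ of
$(v-1)^{-1/2}A$. The latter matrix has one singular value
$\sqrt2+O(1/v)$, and its other singular values are~$1$.
\end{proof}

We can now determine the asymptotic size of $\Dn(n)$.

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta>0$ such that, for every positive integer
$n\equiv\rho\bmod4$,
\[\Dn(n)=\big(c_\rho+O(n^{-\delta})\big)\,n^{n/2},\]
where $c_0,c_1,c_2,c_3$ are given by~\eqref{eq:constants}.
\end{theorem}
\begin{proof}
The upper bound follows from Hadamard's inequality and~\eqref{eq:upper}. For
the lower bound we may assume that $n$ is large. Put
$z=\lfloor n^\delta\rfloor$, so that $z\ge\gamma$ by Lemma~\ref{lem:orders}.
The exponents in the bounds $z^{O(1)}$ below do not depend on~$\delta$. We
choose $\delta$ so small that all these bounds are at most~$n$.

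Take the seed of Lemma~\ref{lem:seeds}, with size $M_1$ and width~$\kappa_1$.
Choose $0\le u<\gamma$ with $\kappa_1+u\equiv n\bmod\gamma$, and note that
$4\mid u$. Put $z_1=\max(M_1,z^4)$. Apply Linnik's theorem to the class $-u-1$
modulo the least power of two exceeding $2z_1^L$. This gives a prime $p$ with
\[z_1^L\le p\le z^{O(1)},\qquad p+1+u\equiv0\bmod\gamma.\]
Since $p\equiv3\bmod4$, the number $p+1$ is a Hadamard order~\cite{Paley}.

Enlarge the seed to order $\nu=p+1+u+\kappa_1$, using the parameter~$z_1$. This
order satisfies~\eqref{eq:nu}. By Lemmas~\ref{lem:singular} and~\ref{lem:sign}
we obtain a sign matrix $A$ for which $\nu^{-1/2}A$ is
$(\rho,O(1/z))$-extremal. Move $u/4$ of the row quadruples and $u/4$ of the
column quadruples of Lemma~\ref{lem:parity} to the border. In the remaining
submatrix, of order $p+1$, all but $O(\gamma\nu/z_1)$ rows have the same
product, and likewise for columns. Make this submatrix even by
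Lemma~\ref{lem:repair}, set the corner to zero, and rescale. These steps move
$\nu^{-1/2}A$ by
\[O\big((\gamma/z_1)^{1/2}+\gamma\nu^{-1/2}\big)=O(1/z).\]
We now have a $(\rho,O(1/z))$-extremal seed of size $p+1$ and width
$\kappa_1+u\equiv n\bmod\gamma$.

Enlarge this seed to order~$n$, using the parameter $p+1$. This is allowed since
$(p+1)^L\le z^{O(1)}\le n$. Lemmas~\ref{lem:singular}, \ref{lem:sign}
and~\ref{lem:det} give a sign matrix of order $n$ whose determinant has absolute
value $(c_\rho+O(1/z))n^{n/2}$.
\end{proof}

\begin{corollary}\label{cor:half}
The limit points of $\Rn(n)$ are exactly $c_0,c_1,c_2,c_3$. In particular,
$\Rn(n)>0.65$ for all sufficiently large~$n$, and $\inf_n\Rn(n)>0$.
\end{corollary}
\begin{proof}
This follows from Theorem~\ref{thm:main}, since $\Dn(n)>0$ for every~$n$.
\end{proof}

\begin{remark}
For $n\equiv3\bmod4$, the theorem says that the ratio of $\Dn(n)$ to Ehlich's
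bound tends to $1$ along the whole residue class. This answers the question
from~\cite{EKLO} quoted in \S\ref{sec:intro}. For $4\mid n$ it gives
$\Rn(n)\to1$. It does not give the equality $\Rn(n)=1$, which is the Hadamard
conjecture.
\end{remark}

\section{Numerical comparisons}\label{sec:numerics}

Table~\ref{tab:compare} sets Theorem~\ref{thm:main} beside the bounds discussed
in \S\ref{sec:intro}. Its second column combines~\cite{BOS} with
Lemma~\ref{lem:orders}, and its third assumes the Hadamard conjecture~(HC). The
fourth column is valid only along special sequences of orders. The last column
is unconditional and is the true limit in each residue class.

\begin{table}[ht]
\centering
\caption{Asymptotic lower bounds on $\Rn(n)$, with decimals truncated.}
\label{tab:compare}
\medskip
\begin{tabular}{|c|c|c|c|c|}
\hline
$n\bmod4$&BOS~\cite{BOS}&BOS~\cite{BOS} under HC&Families in~\cite{survey}
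&Theorem~\ref{thm:main}\\
\hline
&&&&\\[-10pt]
$0$&$\exp(-n^{o(1)})$&$1$&$1$&$1$\\
$1$&$\exp(-n^{o(1)})$&$0.4839$&$0.8577$&$0.8577$\\
$2$&$\exp(-n^{o(1)})$&$0.2341$&$0.7357$&$0.7357$\\
$3$&$\exp(-n^{o(1)})$&$0.1133$&$0.31$&$0.6545$\\
\hline
\end{tabular}
\end{table}

The exponent $\delta$ given by the proof is very small, and we have not tried
to optimise it. The construction therefore says nothing about orders within
reach of computation, and the conjecture of Rokicki \emph{et al.}\ remains open
for a finite range of~$n$.

\begin{thebibliography}{99}

\bibitem{AJM}
B. Alexeev, J. Jasper and D. G. Mixon,
\emph{Asymptotically optimal approximate Hadamard matrices},
arXiv:2511.14653, 2025.

\bibitem{Barba}
G. Barba, Intorno al teorema di Hadamard sui determinanti a valore massimo,
\emph{Giorn.\ Mat.\ Battaglini} \textbf{71} (1933), 70--86.

\bibitem{BOS}
R. P. Brent, J. H. Osborn and W. D. Smith,
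Probabilistic lower bounds on maximal determinants of binary matrices,
\emph{Australas.\ J.\ Combin.} \textbf{66} (2016), 350--364.

\bibitem{Brouwer}
A. E. Brouwer, \emph{An infinite series of symmetric designs},
Report ZW 202/83, Mathematisch Centrum, Amsterdam, 1983.

\bibitem{survey}
P. Browne, R. Egan, F. Hegarty and P. \'O Cath\'ain,
A survey of the Hadamard maximal determinant problem,
\emph{Electron.\ J.\ Combin.} \textbf{28}(4) (2021), \#P4.41.

\bibitem{Craigen}
R. Craigen, Signed groups, sequences, and the asymptotic existence of Hadamard
matrices, \emph{J.\ Combin.\ Theory Ser.\ A} \textbf{71} (1995), 241--254.

\bibitem{Dita}
P. Di\c{t}\u{a}, Some results on the parametrization of complex Hadamard
matrices, \emph{J.\ Phys.\ A} \textbf{37} (2004), 5355--5374.

\bibitem{EKLO}
R. Egan, I. S. Kotsireas, S. London and P. \'O Cath\'ain,
\emph{Recent progress in the construction of Hadamard matrices},
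arXiv:2610.27175, 2026.

\bibitem{Ehlich1}
H. Ehlich, Determinantenabsch\"atzungen f\"ur bin\"are Matrizen,
\emph{Math.\ Z.} \textbf{83} (1964), 123--132.

\bibitem{Ehlich2}
H. Ehlich, Determinantenabsch\"atzung f\"ur bin\"are Matrizen mit
$n\equiv3\bmod4$, \emph{Math.\ Z.} \textbf{84} (1964), 438--447.

\bibitem{Hadamard}
J. Hadamard, R\'esolution d'une question relative aux d\'eterminants,
\emph{Bull.\ Sci.\ Math.} \textbf{17} (1893), 240--246.

\bibitem{IK}
H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory},
Amer.\ Math.\ Soc., Providence, 2004.

\bibitem{Jutila}
M. Jutila, On numbers with a large prime factor II,
\emph{J.\ Indian Math.\ Soc.} \textbf{38} (1974), 125--130.

\bibitem{Kharaghani}
H. Kharaghani, New class of weighing matrices,
\emph{Ars Combin.} \textbf{19} (1985), 69--72.

\bibitem{Kolpakov}
A. Kolpakov, \emph{Hadamard orders in short intervals},
Hexagon 2612.00445v2, 2026 (as cited in~\cite{Young}).

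\bibitem{KN}
L. Kuipers and H. Niederreiter, \emph{Uniform Distribution of Sequences},
Wiley, New York, 1974.

\bibitem{Livinskyi}
I. Livinskyi, \emph{Asymptotic existence of Hadamard matrices},
M.Sc.\ thesis, University of Manitoba, 2012.

\bibitem{MacNeish}
H. F. MacNeish, Euler squares,
\emph{Ann.\ of Math.} \textbf{23} (1922), 221--227.

\bibitem{Mark}
J. Mark, \emph{Sparse multi-base representations and asymptotic existence of
Hadamard matrices}, aiXiv:2611.00465, 2026 (as cited in~\cite{Young}).

\bibitem{McFarland}
R. L. McFarland, A family of difference sets in non-cyclic groups,
\emph{J.\ Combin.\ Theory Ser.\ A} \textbf{15} (1973), 1--10.

\bibitem{Mirsky}
L. Mirsky, Symmetric gauge functions and unitarily invariant norms,
\emph{Quart.\ J.\ Math.} \textbf{11} (1960), 50--59.

\bibitem{Miyamoto}
M. Miyamoto, A construction of Hadamard matrices,
\emph{J.\ Combin.\ Theory Ser.\ A} \textbf{57} (1991), 86--108.

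\bibitem{Paley}
R. E. A. C. Paley, On orthogonal matrices,
\emph{J.\ Math.\ Phys.} \textbf{12} (1933), 311--320.

\bibitem{Rokicki}
T. Rokicki, I. Kazmenko, J-C. Meyrignac, W. P. Orrick, V. Trofimov and
J. Wroblewski, \emph{Large determinant binary matrices: results from Lars
Backstrom's programming contest}, unpublished report, 2010
(as cited in~\cite{BOS}).

\bibitem{Sander}
J. W. Sander, Prime power divisors of binomial coefficients,
\emph{J.\ Reine Angew.\ Math.} \textbf{430} (1992), 1--20.

\bibitem{Turyn}
R. J. Turyn, Hadamard matrices, Baumert--Hall units, four-symbol sequences,
pulse compression, and surface wave encodings,
\emph{J.\ Combin.\ Theory Ser.\ A} \textbf{16} (1974), 313--333.

\bibitem{Wojtas}
M. Wojtas, On Hadamard's inequality for the determinants of order
non-divisible by~4, \emph{Colloq.\ Math.} \textbf{12} (1964), 73--83.

\bibitem{Young}
C. Young, \emph{An asymptotic form of the Hadamard conjecture},
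arXiv:2612.12372, 2026.

\end{thebibliography}
\end{document}
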